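\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Marginals and soft edge of $\beta$-sums]{Positive marginals and soft edge of $\beta$-sums of random matrices via random polar derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The product of two Bessel functions of type $A_{N-1}$ extends the spectrum of a sum $A+UBU^*$ of random matrices to all $\beta>0$. It is an old conjecture that this $\beta$-sum has a nonnegative law. We prove for all $\beta$, $N$, and all spectra of the summands that each of its $N$ ordered particles has a genuine probability distribution, which we describe by a Markov chain of random polar derivatives. As a consequence, the high temperature convolution of Benaych-Georges, Cuenca, and Gorin and of Mergny and Potters preserves positivity. We then use the chain to prove Tracy--Widom universality for $\beta$-sums: for every $\beta>0$ and arbitrary spectra whose free convolution has a regular edge, the $r$-th largest particle converges to the $r$-th point of the Airy$_\beta$ process.
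\end{abstract}

\maketitle

\section{Introduction}

Let $J(a,x)$ be the multivariate Bessel function of type $A_{N-1}$ with multiplicity $k=\beta/2>0$. For $\beta=1,2,4$, the product $J(a,x)J(b,x)$ is the mean of $J(c,x)$, where $c$ is the spectrum of $A+UBU^*$, the self-adjoint matrices $A,B$ have the spectra $a,b$, and $U$ is Haar distributed. For general $\beta$ this identity defines the \emph{$\beta$-sum} of $a$ and $b$ \cite{GM}. If $b$ is a $\beta$-Hermite ensemble, then the $\beta$-sum is the position of a Bessel process with start in $a$. For the start in $0$, Andraus, Hermann, and Voit \cite{AHV} describe the $r$-th largest particle at the soft edge in the freezing regime $\beta\to\infty$, and Ram\'irez, Rider, and Vir\'ag \cite{RRV} do so for fixed $\beta$. In this paper we study the $r$-th largest particle of a general $\beta$-sum.

The first difficulty is that this particle was not known to be a random variable. To be precise, let $C_N:=\{x\in\R^N: x_1\ge\ldots\ge x_N\}$ and $d\omega_\beta(x):=\prod_{i<j}(x_i-x_j)^\beta dx$. For a symmetric Schwartz function $f$, the Dunkl translate $\tau_bf$ is the symmetric Schwartz function with
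\begin{equation}\label{transl}
\int_{C_N}J(c,ix)\,\tau_bf(c)\,d\omega_\beta(c)=J(b,ix)\int_{C_N}J(a,ix)f(a)\,d\omega_\beta(a)\qquad(x\in\R^N).
\end{equation}
Thus $\tau_bf\,d\omega_\beta$ is the law of the $\beta$-sum if $a$ has the law $f\,d\omega_\beta$. It is conjectured that $f\ge0$ implies $\tau_bf\ge0$; see \cite{R,GM} and the recent survey \cite{RV}. This is a continuous form of Stanley's conjecture on Jack polynomials \cite{St}. Our first result proves the conjecture for all one-dimensional marginals.

\begin{theorem}\label{main-pos}
Let $\beta>0$ and $1\le r\le N$. There are unique probability measures $Q_r(a,b)$ on $\R$, weakly continuous in $a,b\in C_N$, such that
\begin{equation}\label{marginal}
\int_{C_N}\varphi(c_r)\,\tau_bf(c)\,d\omega_\beta(c)=\int_{C_N}\Bigl(\int\varphi\,dQ_r(a,b)\Bigr)f(a)\,d\omega_\beta(a)
\end{equation}
for all symmetric Schwartz functions $f$ and bounded Borel functions $\varphi$. Moreover, $Q_r(a,b)=Q_r(b,a)$ is stochastically increasing in all $a_i,b_j$ and is supported in $[a_r+b_N,a_r+b_1]$.
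\end{theorem}

The number $Q_r(a,b)(]z,\infty[)$ is the probability that an explicit Markov chain, driven by Dirichlet variables, produces at least $r$ negative numbers in $N$ steps. We do not prove that the joint law of the $N$ particles is nonnegative; this remains open.

The marginals suffice, however, to settle the positivity problem in the high temperature limit $\beta N/2\to\gamma$. Here the $\beta$-sum turns into the $\gamma$-convolution $\boxplus_\gamma$ of \cite{BCG,MP}, which interpolates between classical and free convolution. It is defined on moment sequences, and these papers leave open whether it preserves positivity. Let $\mathcal M_\gamma\mu$ be the law of the mean of a Dirichlet process with parameter measure $\gamma\mu$.

\begin{theorem}\label{main-high}
For $\gamma>0$ and compactly supported probability measures $\mu,\nu$ on $\R$, $\mu\boxplus_\gamma\nu$ is a compactly supported probability measure. It satisfies $\mathcal M_\gamma(\mu\boxplus_\gamma\nu)=\mathcal M_\gamma\mu*\mathcal M_\gamma\nu$.
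\end{theorem}

We now turn to the soft edge. For a compactly supported probability measure $\mu$ with right endpoint $e_\mu$, let $G_\mu(x):=\int(x-y)^{-1}d\mu(y)$, and let $K_\mu$ be the inverse of $G_\mu$ on $]e_\mu,\infty[$. We identify vectors with their empirical measures. We call a pair $(\mu,\nu)$ \emph{$\delta$-regular} if both supports lie in $[-1/\delta,1/\delta]$, and if
$$Z(g):=K_\mu(g)+K_\nu(g)-1/g$$
has a critical point $g_*$ with $K_\mu(g_*)-e_\mu,\ K_\nu(g_*)-e_\nu\in[\delta,1/\delta]$. We then put
\begin{equation}\label{edge}
E:=Z(g_*),\qquad \sigma:=(Z''(g_*)/2)^{1/3}.
\end{equation}
Here $E$ is the right endpoint of the free convolution $\mu\boxplus\nu$, and regularity means that the two subordination functions at $E$ stay away from the supports. No densities are required. Let $-A_{\beta,r}$ be the $r$-th smallest eigenvalue of the stochastic Airy operator $-\partial_x^2+x+\frac2{\sqrt\beta}B'(x)$ of \cite{RRV}. Thus $A_{\beta,1}$ has the Tracy--Widom law with index $\beta$.

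\begin{theorem}\label{main-edge}
Let $\beta,\delta>0$ and $r\in\mathbb N$. For each large $N$ let $(a,b)\in C_N\times C_N$ be $\delta$-regular with the data $E_N,\sigma_N$ from \eqref{edge}, and let $c_r^N$ have the law $Q_r(a,b)$. Then, in distribution,
$$\lim_{N\to\infty}\frac{N^{2/3}}{\sigma_N}\,(c_r^N-E_N)=A_{\beta,r}.$$
\end{theorem}

For $\beta=2$, Airy limits for such sums are due to Ahn \cite{Ah} and to Ji and Park \cite{JP}. For general $\beta$, the closest result is that of Keating and Xu \cite{KX}, who treat $\beta$-sums of Hermite and Laguerre ensembles in the sense of Laplace transforms. Theorem \ref{main-edge} allows arbitrary regular summands and gives convergence of probability distributions.

Our main tool is a randomization of Laguerre's polar derivative. With the pole at $\infty$ it is the step of the $\beta$-corners process \cite{An,FR}. For $\beta=\infty$ it is the classical operation behind the theorems of Grace and Walsh, which show that the finite free convolution has real zeros; see \cite{MSS}. Each step removes one particle of one summand and changes the other summand. Two macroscopic series of such steps, together with monotonicity, reduce Theorem \ref{main-edge} to the case of a Bessel process. For this last case we follow the method of characteristics of \cite{HL,AH} and the coupling idea of \cite{LY}; see \cite{HXX} for recent general results on such dynamics. We include a short proof of the version which we need.

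The paper is organized as follows. In Section 2 we collect facts on Jack polynomials and derive a recursion for moments of determinants. Section 3 introduces the Markov chain and contains the proofs of Theorems \ref{main-pos} and \ref{main-high}. In Section 4 we analyze the chain for $N\to\infty$. Section 5 treats Bessel processes with general start, and in Section 6 we prove Theorem \ref{main-edge}.

\section{Jack polynomials and moments of determinants}

Let $P_\kappa$ be the monic Jack polynomials with parameter $2/\beta$ in $N$ variables. By \emph{Dirichlet weights} we mean a vector $w$ whose law is the Dirichlet distribution with all parameters equal to $\beta/2$. We use the following known facts.

\begin{enumerate}
\item[(J1)] $J(a,x)=\sum_\kappa d_\kappa P_\kappa(a)P_\kappa(x)$ with $d_\kappa>0$. Moreover, $J(0,x)=1$ and $J(a+t\one,x)=e^{t\sum x_i}J(a,x)$, where $\one=(1,\ldots,1)$; see \cite{BF}.
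\item[(J2)] $P_\kappa(x_1,\ldots,x_{N-1},0)$ is the Jack polynomial in $N-1$ variables if $\kappa_N=0$, and vanishes otherwise. The rule $P_{\kappa+\one}=x_1\cdots x_NP_\kappa$ extends $P_\kappa$ to all decreasing $\kappa\in\mathbb Z^N$. These Laurent polynomials are orthogonal on the torus w.r.t.~$\prod_{i<j}|x_i-x_j|^\beta$, and $P_\kappa(1/x)=P_{(-\kappa_N,\ldots,-\kappa_1)}(x)$; see \cite[Ch.~VI]{Ma}.
\item[(J3)] Let $a\in\R^N$, let $w$ be Dirichlet weights, and let $a'$ be the vector of zeros of $\sum_iw_i\prod_{j\ne i}(x-a_j)$. If $\kappa_N=0$, then $\E P_\kappa(a')/P_\kappa(1^{N-1})=P_\kappa(a)/P_\kappa(1^N)$; see \cite{An} and \cite[Section 6]{OO}. Moreover, $J(a,(t,0,\ldots,0))=\E e^{t\sum w_ia_i}$; see \cite{MP}.
\item[(J4)] $\tau_b$ is continuous on the symmetric Schwartz functions and preserves compactness of supports \cite{Tr,dJ}. If $f(a)=e^{-\|a\|^2/(2t)}$, normalized w.r.t.~$\omega_\beta$, then $\tau_bf\,d\omega_\beta$ is the law at time $t$ of the Bessel process with start in $b$; see \cite{RV}.
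\end{enumerate}

By (J1), the identity $\cE_{a,b}[J(\cdot,x)]=J(a,x)J(b,x)$ of power series in $x$ defines a linear functional $\cE_{a,b}$ on the symmetric polynomials $q$. For symmetric $f\in C_c^\infty(\R^N)$, an expansion of \eqref{transl} gives
\begin{equation}\label{moments}
\int q\,\tau_bf\,d\omega_\beta=\int\cE_{a,b}[q]\,f(a)\,d\omega_\beta(a).
\end{equation}
For integers $s\ge0$ we consider the polynomial
$$W_s(a,\zeta):=\cE_{-a,\zeta}[(c_1\cdots c_N)^s].$$
For $\beta=1,2,4$ this is a moment of the determinant of a difference of two matrices. By (J1), $W_s$ is invariant under a common translation of $a$ and $\zeta$, and
\begin{equation}\label{W-sym}
W_s(a,\zeta)=W_s(-\zeta,-a),\qquad W_s(a,z\one-b)=\cE_{a,b}\Bigl[\prod_i(z-c_i)^s\Bigr].
\end{equation}
For $N=0$ we put $W_s:=1$. From now on we write $z-b$ for $z\one-b$.

For $a\in\mathbb C^n$, a \emph{pole} $\zeta\in\mathbb C$, and Dirichlet weights $w$, the \emph{random polar derivative} of $\prod_i(x-a_i)$ is
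\begin{equation}\label{polar}
\sum_{i=1}^nw_i(\zeta-a_i)\prod_{j\ne i}(x-a_j)=:d\cdot\prod_{i=1}^{n-1}(x-a_i'),\qquad d=\zeta-\sum_{i=1}^nw_ia_i.
\end{equation}
We call $d$ the \emph{pivot}.

\begin{proposition}\label{recursion}
Let $a\in\mathbb C^N$ and $\zeta=(\zeta_1,\zeta')\in\mathbb C^N$, and let $d,a'$ belong to the pole $\zeta_1$. If $d\ne0$ a.s., then $W_s(a,\zeta)=\E[d^s\,W_s(a',\zeta')]$.
\end{proposition}

\begin{proof}
We have $(c_1\cdots c_N)^s=P_{s\one}(c)$. By the orthogonality in (J2), $P_{s\one}$ occurs in $P_\kappa P_\lambda$ only if $P_\lambda(x)=(x_1\cdots x_N)^sP_\kappa(1/x)$. Hence
\begin{equation}\label{W-exp}
W_s(a,\zeta)=(\zeta_1\cdots\zeta_N)^s\sum_{\kappa_1\le s}e_\kappa\frac{P_\kappa(a)P_\kappa(1/\zeta)}{P_\kappa(1^N)}
\end{equation}
with some constants $e_\kappa$; this is the series ${}_1F_0$ of two arguments. The choice $a=\one$ shows that $\sum e_\kappa P_\kappa(y)=\prod_j(1-y_j)^s$. By (J2), the $e_\kappa$ therefore do not depend on $N$. Thus (J3) yields, with the vector $a'$ defined there,
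\begin{equation}\label{W-inf}
\lim_{\zeta_1\to\infty}\zeta_1^{-s}W_s(a,\zeta)=\E W_s(a',\zeta').
\end{equation}
The sum in \eqref{W-exp} is symmetric in $a$ and $1/\zeta$. With \eqref{W-sym} and the notation $\hat x:=-1/x$ we get
\begin{equation}\label{W-inv}
W_s(a,\zeta)=\prod_{i=1}^N(a_i\zeta_i)^s\cdot W_s(\hat a,\hat\zeta).
\end{equation}
Now let $a,\zeta'$ have real nonzero entries. We let $\zeta_1\to0$ in \eqref{W-inv}, apply \eqref{W-inf} to $\hat a$, and use \eqref{W-inv} in $N-1$ variables. This gives
$$W_s(a,(0,\zeta'))=\E\Bigl[\Bigl(-\frac{a_1\cdots a_N}{a_1'\cdots a_{N-1}'}\Bigr)^sW_s(a',\zeta')\Bigr],$$
where the $a'_j$ are the zeros of $\sum w_i/(\hat x-\hat a_i)$. As $1/(\hat x-\hat a_i)=xa_i/(x-a_i)$, they are the zeros in \eqref{polar} for the pole $0$. Putting $x=0$ in \eqref{polar}, we see that the expression in parentheses is $d$. Translation invariance gives the claim for real $\zeta_1$.

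Finally, $W_s$ has degree at most $s$ in each $a_i'$. Hence $d^sW_s(a',\zeta')$ is a polynomial in $\zeta'$ and the coefficients of \eqref{polar}, and the identity extends to complex arguments.
\end{proof}

\section{Random polar derivatives and positivity}

Let $a,\zeta\in\mathbb C^N$. We start with $a$ and apply \eqref{polar} with the poles $\zeta_1,\ldots,\zeta_N$ and independent weights. This produces pivots $d_1,\ldots,d_N$, and Proposition \ref{recursion} shows that
\begin{equation}\label{integer}
W_s(a,\zeta)=\E[\Pi^s]\quad(s=0,1,\ldots),\qquad\Pi=\Pi(a,\zeta):=d_1\cdots d_N,
\end{equation}
whenever the pivots are a.s.~nonzero. Notice that $\Pi$ is bounded, locally uniformly in $(a,\zeta)$. In fact, the largest modulus of a coefficient of a polynomial $\alpha\prod(x-a_i)$ is comparable to $|\alpha|\prod\max(1,|a_i|)$, so one step multiplies it by at most $C_N(1+|\zeta|)$.

We call real data $(a,\zeta)$ \emph{generic} if the $a_i$ are distinct and different from all poles. In this case we put
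$$\cN(a,\zeta):=\#\{k: d_k<0\}.$$
If $a^{(k)}\in\R^{N-k}$ is the vector of zeros after $k$ steps, we consider the counting function
$$F_k(x):=\#\{j\le k:d_j<0\}+\#\{i:a^{(k)}_i>x\}.$$
Thus $F_N$ is the constant $\cN$. For one step with zeros $a\in\R^n$ and pole $\zeta$ we put
\begin{equation}\label{uw}
u_w(x):=x-\Bigl(\sum_i\frac{w_i}{x-a_i}\Bigr)^{-1},\qquad H(x):=\sum_iw_i\frac{\zeta-a_i}{x-a_i}=\frac{\zeta-u_w(x)}{x-u_w(x)}.
\end{equation}
Then $H(x)=d\prod(x-a_i')/\prod(x-a_i)$. Let $\HH$ be the open upper half plane.

\begin{lemma}\label{count}
For generic data, a.s.~all pivots are nonzero, and the zeros remain real and generic. In each step, for all but finitely many real $x$,
\begin{equation}\label{F-step}
F_{k+1}(x)=F_k(x)+\one_{\{u_w(x)>\zeta\}}-\one_{\{u_w(x)>x\}}.
\end{equation}
\end{lemma}

\begin{proof}
The case $n=1$ is clear. For $n\ge2$, the Cauchy--Schwarz inequality gives $\Im u_w<0$ on $\HH$ and $u_w'<0$ on $\R$. Hence the zeros of $H$ are real and simple. The pivot and the values of $H$ at the poles $\zeta_j$ are nonzero linear forms in $w$ and thus a.s.~nonzero. With arguments in $[0,\pi]$, we have
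$$\log d+\sum\log(x-a_i')-\sum\log(x-a_i)=\log(\zeta-u_w(x))-\log(x-u_w(x))$$
on $\HH$, since both sides are branches of $\log H$ whose difference tends to $0$ for $x\to i\infty$. The imaginary parts on $\R$ give \eqref{F-step}.
\end{proof}

\begin{lemma}\label{monotone}
If $(a,\zeta)$ and $(\tilde a,\tilde\zeta)$ are generic with $a_i\le\tilde a_i$ and $\zeta_i\ge\tilde\zeta_i$ for all $i$, then the chains can be coupled with $\cN(a,\zeta)\le\cN(\tilde a,\tilde\zeta)$.
\end{lemma}

\begin{proof}
We show that $F_k\le\tilde F_k$ can be preserved in one step. This inequality means that $\tilde F_k$ is reached from $F_k$ by moving the zeros, one at a time, to the right on the projective line. Here a passage through $\infty$ raises the constant term of the counting function by $1$. We let each zero carry its weight along. As the weights are exchangeable, this defines a coupling.

Fix $x$ outside a finite set. During the motion, $F_k(x)$ jumps by $+1$ when a zero crosses $x$ and is constant otherwise. The point $u_w(x)$ moves to the right on the projective line, and it crosses $x$ exactly when a zero does. The difference of the indicators in \eqref{F-step} jumps by $-1$ at these times. It jumps by $+1$ when $u_w(x)$ crosses $\zeta$, and it does not jump when $u_w(x)$ passes through $\infty$. Hence $F_{k+1}(x)$ does not decrease. Lowering $\zeta$ does not decrease \eqref{F-step} either.
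\end{proof}

We next recover the number of particles above $z$ from the moments \eqref{integer}.

\begin{proposition}\label{law}
Let $f\in C_c^\infty(\R^N)$ be symmetric, $b\in\R^N$, $z\in\R$, and $0\le m\le N$. Then
$$\int\one_{\{\#\{i:\,c_i>z\}=m\}}\,\tau_bf(c)\,d\omega_\beta(c)=\int\PP\bigl(\cN(a,z-b)=m\bigr)f(a)\,d\omega_\beta(a).$$
For generic data, the law of $\cN(a,z-b)$ does not depend on the order of the $b_j$ and is symmetric in $a$ and $b$.
\end{proposition}

\begin{proof}
\emph{Step 1: complex data.} Let $a\in(-\HH)^n$ and $\zeta\in\HH$. Then $d\in\HH$. For $\Im x\ge0$ the set $\{1/(x-v):v\in-\HH\}$ is convex. Hence $u_w(x)\in-\HH$ and $H(x)\neq0$, so that $a'\in(-\HH)^{n-1}$. For $s\in\mathbb C$ we may thus define
$$\Psi_s(a,\zeta):=\E\exp\Bigl(s\sum_k\log d_k\Bigr)=\E[d_1^s\,\Psi_s(a',\zeta')]\qquad\text{on }(-\HH)^N\times\HH^N.$$
By induction, $\Psi_s$ is symmetric in $a$ and holomorphic, because a symmetric holomorphic function of the zeros is holomorphic in the coefficients. By translation invariance, $\Psi_s(a,z-b)$ is defined for real $a,b$ and is holomorphic in $z\in\HH$.

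For $\Re s>0$, $\Psi_s$ extends continuously to generic real data with the value $\E[|\Pi|^se^{i\pi s\cN}]$. This follows by induction from Lemma \ref{count}, the bound on $\Pi$, and dominated convergence.

\emph{Step 2: complex exponents.} We claim that for $z\in\HH$ and $s\in\mathbb C$,
\begin{equation}\label{complex-s}
\int\prod_i(z-c_i)^s\,\tau_bf(c)\,d\omega_\beta(c)=\int\Psi_s(a,z-b)f(a)\,d\omega_\beta(a).
\end{equation}
For integers $s\ge0$ this follows from \eqref{moments}, \eqref{W-sym}, and \eqref{integer}. If $|a_i|\le R$ and $|\zeta|,|x|\ge10R$, then all numbers $(1-a_i/\zeta)/(1-a_i/x)$ have positive real parts, so $H(x)\ne0$. Hence for $|z|\to\infty$ all zeros stay bounded, and $d_k=z+O(1)$. For large $|z|$, both sides of \eqref{complex-s}, multiplied by $z^{-Ns}$, are therefore entire in $s$ of exponential type less than $\pi$. Carlson's theorem gives \eqref{complex-s} for large $|z|$, and holomorphy gives it on $\HH$.

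\emph{Step 3: separation of the counts.} Let $z$ tend to the real axis, and take $s=1+it$. We obtain
\begin{equation}\label{separate}
\sum_{m=0}^N(-1)^me^{-\pi mt}\,\hat\rho_m(t)=0\quad(t\in\R),\qquad\hat\rho_m(t):=\int e^{(1+it)v}\,d\rho_m(v).
\end{equation}
Here $\rho_m$ is the difference of two finite signed measures: the law of $\sum\log|z-c_i|$ on $\{\#\{i:c_i>z\}=m\}$, and the law of $\log|\Pi|$ on $\{\cN=m\}$. All $\rho_m$ are supported in some half line $]-\infty,C]$. Hence $e^{-iCt}\hat\rho_0(t)$ extends to a bounded holomorphic function on $-\HH$. By \eqref{separate}, it is $O(e^{-\pi t})$ for $t\to+\infty$. Its logarithm is thus not integrable w.r.t.~$dt/(1+t^2)$, which forces $\rho_0=0$. We multiply \eqref{separate} by $e^{\pi t}$ and repeat the argument. Thus all $\rho_m$ vanish, which proves the first claim.

For the second claim, apply Steps 2 and 3 to two chains. By \eqref{W-sym} and \eqref{integer}, their integer moments agree.
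\end{proof}

\begin{proof}[Proof of Theorem \ref{main-pos}]
Let $a$ have distinct entries. Off the finite set $\{a_i+b_j\}$, the function $z\mapsto\PP(\cN(a,z-b)\ge r)$ is continuous by Lemma \ref{count} and nonincreasing by Lemma \ref{monotone}. By \eqref{F-step} we have $F_{k+1}(\zeta)=F_k(\zeta)$, so that $\cN(a,\zeta\one)=\#\{i:a_i>\zeta\}$. By Lemma \ref{monotone}, our function is therefore $1$ for $z<a_r+b_N$ and $0$ for $z>a_r+b_1$. Hence
\begin{equation}\label{def-Q}
Q_r(a,b)(]z,\infty[):=\PP(\cN(a,z-b)\ge r)
\end{equation}
defines a probability measure. It increases stochastically in $a$ and $b$, and it is shifted by $t$ if $a$ or $b$ is. Its quantiles are thus $1$-Lipschitz in $a$ and in $b$ for the maximum norm, and it extends continuously to all $a$.

Proposition \ref{law} gives the symmetry and, for $f\in C_c^\infty$, Eq.~\eqref{marginal}. By (J4), \eqref{marginal} extends to Schwartz functions. Uniqueness follows from continuity.
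\end{proof}

\begin{proof}[Proof of Theorem \ref{main-high}]
Let $\beta=2\gamma/N$, and choose uniformly bounded $a,b\in C_N$ whose empirical measures tend to $\mu,\nu$. Put $q_j(c):=N^{-1}\sum c_i^j$. The law of large numbers of \cite{BCG} states that
\begin{equation}\label{LLN}
\cE_{a,b}[q_{j_1}\cdots q_{j_l}]\to m_{j_1}\cdots m_{j_l}\qquad(N\to\infty),
\end{equation}
where $(m_j)$ is the sequence which defines $\mu\boxplus_\gamma\nu$. By \eqref{marginal} and \eqref{moments}, $\cE_{a,b}[q_j]$ is the $j$-th moment of the probability measure $N^{-1}\sum_rQ_r(a,b)$. These measures live on a fixed compact interval. Hence they converge to a probability measure $\rho$ with the moments $m_j$.

By (J3), $J(c,(t,0,\ldots,0))$ is the Laplace transform of $\mathcal M_\gamma c$. Its Taylor coefficients are polynomials in the $q_j(c)$ which depend only on $\gamma$. We apply $\cE_{a,b}$ and \eqref{LLN} and obtain $\mathcal M_\gamma\rho=\mathcal M_\gamma\mu*\mathcal M_\gamma\nu$.
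\end{proof}

\section{Limit results for the polar derivatives for $N\to\infty$}

From now on $\beta$ is fixed. We write $A\asymp B$ if $A/B$ lies between positive constants independent of $N$. We write $A\prec B$ or $A=O_\prec(B)$ if $\PP(|A|>N^\epsilon B)\le N^{-q}$ for all $\epsilon,q>0$ and large $N$, uniformly in the parameters involved.

We first express the edge scaling in a form which the chain preserves. Let $(\mu,\nu)$ be $\delta$-regular, and let $V_\mu$ be the variance of $1/(K_\mu(g_*)-y)$ under $\mu$. The equation $Z'(g_*)=0$ is equivalent to
\begin{equation}\label{critical}
V_\mu V_\nu=g_*^4.
\end{equation}
Hence $\mu$ and $\nu$ have variances $\asymp1$. The function $U_\mu(x):=x-1/G_\mu(x)$ is a constant plus the Cauchy transform of a positive measure of mass $\operatorname{Var}\mu$ on the convex hull of the support. It is thus decreasing and locally uniformly convex on $]e_\mu,\infty[$. Consequently $h\mapsto K_\mu(1/h)$ and $h\mapsto Z(1/h)$ are locally uniformly convex, $g_*$ is unique, and $\sigma\asymp1$.

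Let $x_\mu(u)$ be the inverse of $U_\mu$. It is holomorphic in a fixed neighborhood of $u_*:=K_\mu(g_*)-1/g_*$. Given the number $N$ of particles and $z\in\R$, we put
$$g(u):=\frac1{x_\mu(u)-u},\qquad R(u):=N\bigl(g(u)-G_\nu(z-u)\bigr).$$
As $K_\mu(g(u))-1/g(u)=u$, we have
\begin{equation}\label{ZR}
Z(g(u))-z=K_\nu(g(u))-K_\nu(G_\nu(z-u))=-\chi(u)R(u)/N
\end{equation}
with a smooth difference quotient $\chi\asymp1$. Let $z=E+\sigma sN^{-2/3}$ with $s$ bounded. Then $\chi(u_*)=|K_\nu'(g_*)|+o(1)$, and $Z'(g_*)=0$ means $g'(u_*)=1/|K_\nu'(g_*)|$. With $\rho:=\sigma/|K'_\nu(g_*)|$ we get $\max R=(\rho s+o(1))N^{1/3}$ and $R''(u_*)=-(2\rho^3+o(1))N$, where the maximum is taken over real $u$ near $u_*$. Hence
\begin{equation}\label{s-R}
s=\frac{\max R}{|R''(u_*)/2|^{1/3}}+o(1).
\end{equation}

We call a sequence of vectors $b\in\R^N$ \emph{spread} if there are $\delta'>0$, intervals $I$ of length $\delta'$, and $L=o(N^{1/3})$ such that each interval $I'\subset I$ contains at least $\delta'N|I'|-L$ entries of $b$. The following result is the central step for Theorem \ref{main-edge}.

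\begin{proposition}\label{reduction}
Let $(a,b)$ be $\delta$-regular, $z=E+\sigma sN^{-2/3}$ with $s$ bounded, and $n=\lfloor\varepsilon N\rfloor$ with fixed $\varepsilon\in]0,1[$. Let $b'\in\R^{N-n}$ and a probability measure $\nu$ with variance at least $\delta_1>0$ both live in $[\min b,\max b]$. Assume that
$$\sup_x\bigl|\#\{b_j'\le x\}+n\,\nu(]-\infty,x])-\#\{b_j\le x\}\bigr|=o(N^{1/3}),$$
and that $(a,z-b')$ is generic. Let $X\in\R^n$ be the vector of zeros obtained from $a$ with the poles $\zeta_j=z-b_j'$. Then, with probability tending to $1$:
\begin{enumerate}
\item All $N-n$ pivots are positive, $(X,\nu)$ is $\delta_2$-regular for a fixed $\delta_2>0$, and its data \eqref{edge} satisfy $z=E'+\sigma'(s+o(1))n^{-2/3}$.
\item If $\varepsilon\le\varepsilon_0(\delta,\delta_1)$, then $X$ is spread.
\end{enumerate}
\end{proposition}

We prepare the proof by two lemmas. Let $g,R,u_*$ belong to $(a,b)$, and fix $u\in\mathbb C$ near $u_*$. We use the coordinate $y(x):=1/(u-x)$, in which the equation $H=0$ for the new zeros keeps its form. With $N_k:=N-k$ and $\eta_k:=y(\zeta_k)$, we define the deterministic \emph{characteristic}
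$$y_0:=-g(u),\qquad N_{k+1}y_{k+1}:=N_ky_k-\eta_{k+1},\qquad x_k:=u-1/y_k.$$
Its endpoint $x(u):=x_{N-n}$ satisfies, uniformly in a complex neighborhood of $u_*$,
\begin{equation}\label{endpoint}
\frac n{x(u)-u}=R(u)+nG_\nu(z-u)+o(N^{1/3}).
\end{equation}
At time $k$ we put
\begin{equation}\label{def-p}
p_i:=\frac1{y(a_i^{(k)})-y_k}=\frac1{y_k^2}\Bigl(\frac1{x_k-u}-\frac1{x_k-a_i^{(k)}}\Bigr),
\end{equation}
and
$$t_j:=\sum_ip_i^j,\quad m_j:=\frac{t_j}{N_k},\quad\omega_j:=\sum_iw_ip_i^j,\quad\xi:=\eta_{k+1}-y_k,\quad h:=\frac\xi{N_{k+1}}.$$
At time $0$ we have $t_1=0$, and our aim is to show that $t_1$ stays small.

Given the past, $\omega_j-m_j$ is centered. Write $w$ as a vector of i.i.d.~gamma variables divided by their sum, which is independent of $w$. The Marcinkiewicz--Zygmund inequality then bounds the conditional $L^q$-norms by
\begin{equation}\label{dirichlet}
\|\omega_j-m_j\|_q\le C_qN^{-1}\Bigl(\sum_i|p_i|^{2j}\Bigr)^{1/2}.
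\end{equation}
Below, sums of such martingale differences are always estimated by \eqref{dirichlet} and Burkholder's inequality.

Let $p_i^+,t_j^+$ be formed with the new zeros and the old point $y_k$. The quotient $\prod(1-p_i^+y)/\prod(1-p_iy)$ is proportional to $\sum w_i(1-p_i\xi)/(1-p_iy)$. Hence
\begin{equation}\label{step1}
t_j^+=t_j-j\ell_j,\quad\text{where}\quad\sum_{j\ge1}\ell_jy^j=\log\Bigl(1+\sum_{j\ge1}v_jy^j\Bigr),\quad v_j:=\frac{\omega_j-\xi\omega_{j+1}}{1-\xi\omega_1}.
\end{equation}
In particular, $\ell_1=v_1$, $\ell_2=v_2-v_1^2/2$, and $\ell_3=v_3-v_1v_2+v_1^3/3$. As $y_{k+1}=y_k-h$, the variables at time $k+1$ are $p_i^+/(1+hp_i^+)$. If all $|hp_i^+|\le1/2$, their power sums are
\begin{equation}\label{step2}
t_j'=t_j^+-jh\,t_{j+1}^++O\Bigl(|h|^2\sum_i|p_i^+|^{j+2}\Bigr).
\end{equation}

\begin{lemma}\label{real}
There is $\delta_3>0$ such that for real $u$ with $|u-u_*|\le\delta_3$ and each $q$, with probability $1-O(N^{-q})$,
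$$F_k(x_k)=0\quad\text{and}\quad|t_1|\le N^{1/4}\qquad\text{for all }k\le N-n.$$
\end{lemma}

\begin{proof}
For small $\delta_3$ we have $-\eta_k\asymp1$ and, by \eqref{endpoint}, $-y_k\asymp1$. Put $r:=N_k/m_2$, and let $r_0$ be its initial value. We first show that
\begin{equation}\label{r-det}
r_0-\sum_{\text{steps before }k}\xi^2\asymp N\qquad(k\le N-n).
\end{equation}
We have $\xi^2N_k/N_{k+1}=\eta_{k+1}^2+N_{k+1}y_{k+1}^2-N_ky_k^2$. For $u=u_*$, the sum of $\xi^2$ over all steps is therefore $NV_b-nV+o(N)$, where $V\asymp1$ is the variance of $1/(z-u_*-y)$ under $\nu$. Moreover, $r_0=Ng_*^4/V_a=NV_b$ by \eqref{def-p} and \eqref{critical}. This gives \eqref{r-det} for $u=u_*$, and thus for small $\delta_3$.

We now stop the chain as soon as one of
$$F_k(x_k)=0,\qquad|t_1|\le N^{1/4},\qquad C_1^{-1}N\le r\le C_1N,\qquad|t_3|\le C_2N$$
fails. Before this time all zeros lie below $x_k$, so $p_i\le C$ by \eqref{def-p}. Hence $\sum|p_i|^j=O(N^{j/3})$ for $j\ge3$. By \eqref{dirichlet},
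$$\omega_1\prec N^{-1/2},\qquad\omega_j-m_j\prec N^{j/3-1}\quad(j\ge2).$$
The number $H(x_k)$ is a positive multiple of $1-\xi\omega_1>0$. Thus $u_w(x_k)$ does not lie between $x_k$ and the pole, and \eqref{F-step} gives $F_{k+1}(x_k)=0$. It follows that $p_i^+\le C$ and, by \eqref{step1}, $\sum|p_i^+|^3=O(N)$. Hence $hp_i^+=O(N^{-2/3})$. In particular no new zero lies between $x_k$ and $x_{k+1}$, and $F_{k+1}(x_{k+1})=0$. Now \eqref{step1} and \eqref{step2} yield
\begin{align*}
t_1'-t_1&=\xi(\omega_2-m_2)+(\xi^2m_2-1)\omega_1+O_\prec(N^{-5/6}),\\
t_2'-t_2&=2\xi(\omega_3-m_3)-2m_2+\xi^2m_2^2+O_\prec(N^{-1/3}),\\
t_3'-t_3&=3\xi(\omega_4-m_4)+3(\xi^2m_2-1)\omega_3-3\xi m_2^2+\xi^3m_2^3+O_\prec(N^{-1/6}).
\end{align*}
Summed over the steps, the martingale parts of these lines are $O_\prec(N^{1/6})$, $O_\prec(N^{1/2})$, and $O_\prec(N^{5/6})$ respectively.

The first line and Gronwall's lemma give $t_1\prec N^{1/6}$. The second line gives
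$$r'-r=-\xi^2-2\xi(\omega_3-m_3)/m_2^2+O_\prec(N^{-1/3}).$$
Hence $r$ differs from \eqref{r-det} by $O_\prec(N^{2/3})$, and its bounds do not fail if $C_1$ is large. The third line and Gronwall's lemma give $|t_3|\le CN$ with $C$ independent of $C_2$. For large $C_2$, the chain is therefore stopped only with probability $O(N^{-q})$.
\end{proof}

\begin{lemma}\label{complex}
Let $-\Im u\asymp1$, $|x(u)-u|\asymp1$, and $\Im x(u)\ge N^{-3/4}$. Then
$$G_X(x(u))-\frac1{x(u)-u}\prec\frac1{N\Im x(u)}.$$
\end{lemma}

\begin{proof}
The map $y$ sends $\HH$ to a disc of radius $\asymp1$. After an affine change of $y$, which preserves the recursion for $y_k$, this is the unit disc. All zeros and poles then lie on the unit circle. Put $D:=1-|y_k|^2$ and $M=M_k:=N_kD$. A direct computation gives
\begin{equation}\label{ward}
M_k-M_{k+1}=\frac{N_k}{N_{k+1}}|\xi|^2,\qquad\frac1{N_k}\sum_i|p_i|^2=\frac{1+2\Re(y_km_1)}D.
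\end{equation}
Hence $M_k\ge M_{N-n}\asymp N\Im x(u)$. Moreover, $|p_i|,|p_i^+|\le2/D$ and $D/2\le|\xi|\le2$.

We stop when $|m_1|>N^{1/10}/M$. Before this time, \eqref{dirichlet} and \eqref{ward} give
$$\omega_1\prec M^{-1/2},\quad\omega_j-m_j\prec M^{-1/2}D^{1-j},\quad v_1\prec|\xi|/D,\quad v_2\prec|\xi|/D^2.$$
The second identity in \eqref{ward}, applied to the new zeros, shows that $\sum|p_i^+|^2=O(N/D)$. Hence \eqref{step1} and \eqref{step2} give the same formula for $t_1'-t_1$ as above, now with the error $O_\prec(|\xi|^2/(MD))$. Therefore
$$m_1'-m_1=\frac{\xi^2m_2}{N_{k+1}}\,m_1+\theta_k+O_\prec\Bigl(\frac{|\xi|^2}{M^2}\Bigr),$$
where the $\theta_k$ are martingale differences with $\|\theta_k\|_q\le C_q|\xi|M^{-3/2}$. By \eqref{ward}, the last two terms sum up to time $k$ to $O_\prec(1/M_k)$. The coefficient of $m_1$ is at most $(1+2|m_1|)(M_k-M_{k+1})/M_k$ in modulus, so the growth factor from time $j$ to time $k$ is at most $2M_j/M_k$. Gronwall's lemma yields
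$$m_1\prec\frac1{M_k}+\sum_{j<k}\frac1{M_j}\cdot\frac{M_j-M_{j+1}}{M_j}\cdot\frac{M_j}{M_k}\prec\frac1{M_k}.$$
Thus the chain is stopped only with negligible probability, and \eqref{def-p} gives the claim.
\end{proof}

To pass from Cauchy transforms to counting functions we use that, for each probability measure $\mu$ with compact support and $z=x+i\eta\in\HH$,
\begin{equation}\label{pleijel}
\pi\mu(]x,\infty[)=\Im\int\log(z-y)\,d\mu(y)-\eta\Re G_\mu(z)+O(\eta|\Im G_\mu(z)|).
\end{equation}
This form of Pleijel's formula is checked directly for point masses.

\begin{proof}[Proof of Proposition \ref{reduction}]
(1) Put $\gamma:=G_\nu(z-u_*)$. By \eqref{endpoint}, $x'(u_*)=-V/\gamma^2+o(1)$. We may thus assume that $-x'(u)\asymp1$ for $|u-u_*|\le\delta_3$.

We apply Lemma \ref{real} on a grid of mesh $1/N$. It shows that all pivots are positive and that $\max X\le x(u_*+\delta_3)$. Moreover $\min X\ge\min a$: below all zeros we have $u_w(x)\le\sum w_ia_i$, and this is less than $\zeta$ if the pivot is positive. For $|u-u_*|\le\delta_3/2$, the point $x(u)$ has a distance $\asymp1$ from $X$. Hence \eqref{def-p} gives, for all these $u$,
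$$G_X(x(u))=\frac1{x(u)-u}+O(N^{-3/4}),\qquad\text{i.e.,}\qquad U_X(x(u))=u+O(N^{-3/4}).$$
All derivatives of $U_X$ are bounded there. By interpolation, $-U_X'\asymp1$, and so $x_X(u)=x(u)+O(N^{-3/4})$ on a slightly smaller interval.

Let $R_X$ be the function $R$ of the pair $(X,\nu)$ with $n$ particles. By \eqref{endpoint}, $R_X=R+o(N^{1/3})$. As both functions have third derivatives $O(N)$, also $R_X''=R''+o(N)$. By \eqref{ZR}, the function $Z$ of $(X,\nu)$ now has an interior minimum with the value $z+O(N^{-2/3})$. Hence $(X,\nu)$ is regular, and \eqref{s-R}, applied to both pairs, completes the proof of (1).

(2) For bounded complex $v$, \eqref{endpoint} gives
$$x(u_*+\varepsilon v)=u_*+\frac1\gamma+\frac\varepsilon{\gamma^2}(\rho^3v^2-Vv)+O(\varepsilon^2)+o(1),$$
where $\gamma,\rho,V\asymp1$ uniformly in $\varepsilon$. At $v=V/(2\rho^3)-i$, the quadratic polynomial is real and has a nonzero derivative. For small fixed $\varepsilon$, the function $x(u)$ thus has a holomorphic inverse $u(x)$ with $\Im u(x)\le-\varepsilon/2$ on a disc of fixed radius with real center. On the real diameter of this disc, $m(x):=1/(x-u(x))$ satisfies $-\Im m\asymp1$.

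By Lemma \ref{complex} and a grid argument, $G_X-m\prec1/(N\Im x)$ simultaneously for all $x$ in the disc with $\Im x\ge N^{-3/4}$. We apply \eqref{pleijel} with $\eta=N^{-3/4}$ at two points $x_1<x_2$ in the middle half of the diameter. The difference of the logarithmic integrals is the integral of $G_X$ along a rectangular path of fixed height. Hence
$$\#\{i:X_i\in]x_1,x_2]\}=\frac n\pi\int_{x_1}^{x_2}|\Im m(x)|\,dx+O(N^{1/4}),$$
and $X$ is spread.
\end{proof}

\section{The soft edge of Bessel processes with general start}

After a linear time change, the Bessel process of type $A_{n-1}$ solves
$$d\lambda_i=\sqrt{\frac2{\beta n}}\,dB_i+\frac1n\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j},\qquad\lambda(0)=X\in C_n.$$
By \cite{CL}, this equation has a unique strong solution in $C_n$ with integrable drift terms for all $\beta>0$ and all $X$. We write $G:=G_X$.

\begin{proposition}\label{bessel}
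Let $X\in[-1/\delta,1/\delta]^n$, $\tau\in[\delta,1/\delta]$, and $\tau G'(u_*)=-1$ for some $u_*\ge\max X+\delta$. Put $E:=u_*+\tau G(u_*)$ and $\sigma^3:=\tau^3G''(u_*)/2$. Then $n^{2/3}(\lambda_r(\tau)-E)/\sigma\to A_{\beta,r}$ in distribution.
\end{proposition}

If $\nu$ is the centered semicircle law with variance $\tau$ and $(X,\nu)$ is regular, then $Z(g)=K_X(g)+\tau g$. Hence the assumption holds, and $E,\sigma$ are the data \eqref{edge}.

\begin{proof}
Let $G_t$ be the Cauchy transform of $\lambda(t)$, and put $z_t(u):=u+tG(u)$. By \cite{Bi}, the Cauchy transform $m_t$ of the free convolution of $X$ with the semicircle law of variance $t$ satisfies $m_t(z_t(u))=G(u)$ whenever $u,z_t(u)\in\HH$.

For $t\in\mathcal T:=[\tau-n^{-1/4},\tau]$, define $u_t$ near $u_*$ by $tG'(u_t)=-1$, and put $E_t:=z_t(u_t)$. As $G''(u_*)\asymp1$, $m_t$ is near $E_t$ a real power series in $\sqrt{z-E_t}$ with
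\begin{equation}\label{sqrt}
m_t(z)=m_t(E_t)-(\sigma^{-3/2}+O(n^{-1/4}))\sqrt{z-E_t}+O(|z-E_t|),\qquad\frac{dE_t}{dt}=m_t(E_t).
\end{equation}
It\^o's formula gives
\begin{equation}\label{ito}
dG_t(z)=-G_tG_t'\,dt+\frac{2/\beta-1}{n^2}\sum_i\frac{dt}{(z-\lambda_i)^3}+\sqrt{\frac2{\beta n^3}}\sum_i\frac{dB_i}{(z-\lambda_i)^2}.
\end{equation}
We fix a small $\epsilon>0$ and put $\Delta_s:=G_s(z_s(u))-G(u)$. All statements below hold with probability $1-O(n^{-q})$ for each $q$.

\emph{Step 1: a local law.} Let $u\in\HH$, $I:=|\Im G(u)|$, and $\eta_s:=\Im z_s(u)=\Im u-sI$. Assume that $n\eta_tI\ge n^{2\epsilon}$, and stop when $|\Delta_s|>n^\epsilon/(n\eta_s)$. Before this time,
$$\frac1n\sum_i|z_s-\lambda_i|^{-2}=\frac{|\Im G_s(z_s)|}{\eta_s}\le(1+n^{-\epsilon})\frac I{\eta_s}.$$
By \eqref{ito}, $d\Delta_s=-\Delta_sG_s'(z_s)\,ds+dY_s$. Here $Y$ has drift $O(I/(n\eta_s^2))$ and quadratic variation rate $O(I/(n^2\eta_s^3))$, so $Y_s\prec1/(n\eta_s)$. The growth factor from $s$ to $t$ is at most $2\eta_s/\eta_t$. As in Lemma \ref{complex}, we get $\Delta_t\prec1/(n\eta_t)$. A grid argument in $u$ now gives
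\begin{equation}\label{local}
|G_t(z)-m_t(z)|\le\frac{n^\epsilon}{n\Im z}
\end{equation}
for all $t\in\mathcal T$ and all $z$ in a fixed neighborhood of $E_t$ with $n\Im z\,|\Im m_t(z)|\ge n^{2\epsilon}$.

\emph{Step 2: no outliers.} Let $t\in\mathcal T$ and $u:=u_t+n^{-1/3+\epsilon}$. For $s\le t$ put
$$\ell:=|G'(u)|^{-1}-s,\qquad M:=n\ell^3,\qquad q_j:=\frac1n\sum_i(z_s(u)-\lambda_i)^{-j}.$$
Then $M\ge cn^{3\epsilon}$. Initially $\Delta=0$, $1/q_2=\ell$, and $\ell^3q_3\asymp1$. We stop when one of
$$|\Delta|\le\ell M^{-2/3},\qquad|1/q_2-\ell|\le\ell M^{-1/4},\qquad|\log(\ell^3q_3)|\le C_0$$
fails. Up to this time no particle reaches $z_s(u)$, and $q_{3+j}\le C\ell^{-3-2j}M^{j/3}$. By \eqref{ito}, the drifts of $\Delta,q_2,q_3$ are
$$\Delta q_2+O(q_3/n),\qquad q_2^2+2\Delta q_3+O(q_4/n),\qquad3q_2q_3+3\Delta q_4+O(q_5/n),$$
and $q_j$ has quadratic variation rate $O(q_{2j+2}/n^2)$. This leads to the following bounds:
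$$\begin{array}{l|ccc}
&\ell\Delta&1/q_2-\ell&\log(\ell^3q_3)\\\hline
\text{drift}&O(\ell M^{-11/12})&O(M^{-2/3})&O(\ell^{-1}M^{-1/4})\\
\text{quadratic variation rate}&O(\ell^3M^{-5/3})&O(\ell M^{-1})&O(\ell^{-1}M^{-1/3})
\end{array}$$
Each entry decays faster than $1/\ell$ as a function of $\ell$, so its time integral is at most $C\ell$ times its current value. We obtain $\Delta\prec\ell M^{-5/6}$ and $1/q_2-\ell\prec\ell M^{-1/2}$, while $\log(\ell^3q_3)$ changes by $o(1)$. Hence we never stop, and $\lambda_1(s)<z_s(u)$ for $s\le t$. Using a grid of mesh $1/n$, we conclude that $\lambda_1(t)\le E_t+Cn^{-2/3+2\epsilon}$ on $\mathcal T$.

\emph{Step 3: rigidity.} Put $K:=\lfloor n^{1/120}\rfloor$, $L:=n^{3\epsilon}\le K^{1/4}$, and
$$x_i(T):=n^{2/3}(\lambda_i(t)-E_t)/\sigma,\qquad t=\tau+\sigma^2n^{-1/3}T,\quad T\in[-K,0].$$
We apply \eqref{pleijel} to both measures in \eqref{local}, with $\eta$ determined by $n\eta|\Im m_t(x+i\eta)|=n^{2\epsilon}$. It shows that on intervals near $E_t$ their masses differ by $O(n^{-1+2\epsilon})$. With Step 2 and \eqref{sqrt} we get
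\begin{equation}\label{rigid}
|x_i+(3\pi i/2)^{2/3}|\le Li^{-1/3}\qquad(i\le K^{12}).
\end{equation}
By \eqref{sqrt} and \eqref{local}, $S(v):=\sum_j(v-x_j)^{-1}-\sigma n^{1/3}m_t(E_t)$ satisfies
$$S(iK^2)=-\sqrt{iK^2}+O(LK^{-2}),\qquad S(iK^8)=O(K^4).$$
The second bound implies $\sum_{j>K^{12}}x_j^{-2}=O(K^{-4})$. In the terms of $S(iK^2)$ with $j>K^{12}$, we may thus replace $iK^2$ by any of $x_1,\ldots,x_K$ at a total cost $O(K^{-2})$. In the other terms, we may replace $x_j$ by $-(3\pi j/2)^{2/3}$ at a total cost $O(LK^{-2})$. Therefore, for $i\le K$,
\begin{equation}\label{short}
dx_i=\sqrt{2/\beta}\,dB_i+\Bigl(\sum_{j\le K^{12},\,j\ne i}\frac1{x_i-x_j}+C_K+O(LK^{-2})\Bigr)dT
\end{equation}
with rescaled Brownian motions $B_i$ and a constant $C_K$ which depends only on $K$.

\emph{Step 4: coupling.} Let $\tilde x$ be the rescaled process for $X=0$ and $\tau=1$, driven by the same $B_i$ on $[-K,0]$. The differences $D_i:=x_i-\tilde x_i$ are absolutely continuous, and by \eqref{short},
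$$D_i'=\sum_{j\le K^{12},\,j\ne i}\frac{D_j-D_i}{(x_i-x_j)(\tilde x_i-\tilde x_j)}+O(LK^{-2})\qquad\text{a.e.}\quad(i\le K).$$
The denominators are positive. By \eqref{rigid} they are $O(K^{4/3})$ for $j\le2K$, and $|D_j|\le2LK^{-1/3}$ for $K<j\le K^{12}$. Hence $D:=\max_{i\le K}D_i$ satisfies $D'\le-cK^{-1/3}D$ a.e.~on $\{D\ge4LK^{-1/3}\}$. As $D(-K)\le2L$, we get $D(0)\le4LK^{-1/3}$. By symmetry, $x_r(0)-\tilde x_r(0)\to0$. Finally, $\tilde x_r(0)$ is the rescaled $r$-th largest particle of the $\beta$-Hermite ensemble, which tends to $A_{\beta,r}$ by \cite{RRV}.
\end{proof}

\section{Limit results for the largest particles of $\beta$-sums}

We write $\Phi(a,b,z):=Q_r(a,b)(]z,\infty[)$, where the vectors need not be ordered. By Proposition \ref{law} we may use the poles in any order. In the situation of Proposition \ref{reduction}, the Markov property thus gives, uniformly in $b''\in\R^n$ with $(a,z-b'')$ generic,
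\begin{equation}\label{markov}
\Phi(a,(b',b''),z)=\E\,\Phi(X,b'',z)+o(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main-edge}]
Let $s$ be a continuity point of the law of $A_{\beta,r}$. We prove that
\begin{equation}\label{goal}
\Phi(a,b,z)\to\PP(A_{\beta,r}>s)\qquad\text{for}\quad z=E_N+\sigma_N(s+o(1))N^{-2/3}.
\end{equation}
By monotonicity, changes of $a$ and $z$ of size $O(1/N)$ are harmless. We may therefore assume that all data below are generic.

\emph{Step 1: $b$ is spread.} Let $I,\delta',L$ be as in the definition. We may assume that $I\subset[\min b,\max b]$ and $L\ge N^{1/4}$. Let $\nu$ be the semicircle law on the middle third of $I$, with center $b_0$ and variance $\tau$. Take $n=\lfloor\varepsilon N\rfloor$ with $\varepsilon$ so small that the density of $n\nu$ is at most $\delta'N/2$.

Let $Y\in C_n$ have a density proportional to $\exp(-\beta n\|y-b_0\one\|^2/(4\tau))$ w.r.t.~$\omega_\beta$. By the rigidity of $\beta$-Hermite ensembles \cite{BEY}, with probability tending to $1$, $Y$ lies in the middle half of $I$, and $|\#\{Y_j\le x\}-n\nu(]-\infty,x])|\le L$ for all $x$.

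The function $\Theta(x):=\#\{b_j\le x\}-n\nu(]-\infty,x])$ satisfies $\Theta(y)-\Theta(x)\ge\delta'N(y-x)/2-L$ for $x<y$ in $I$. Its running maximum $\bar\Theta$ thus exceeds it by at most $L$. We define $b^\pm\in\R^{N-n}$ by their distribution functions $\#\{b_j^\pm\le x\}$. Outside $I$ these equal $\Theta$. Inside $I$ they equal $\lfloor\bar\Theta\mp3L\rfloor$, truncated to $[\Theta(\inf I),\Theta(\sup I)]$. The truncation has no effect on the middle half of $I$. Hence, on the event above, the ordered vectors satisfy
$$(b^-,Y)\le b\le(b^+,Y).$$
By the monotonicity in Theorem \ref{main-pos},
$$\E\Phi(a,(b^-,Y),z)-o(1)\le\Phi(a,b,z)\le\E\Phi(a,(b^+,Y),z)+o(1).$$
Proposition \ref{reduction} applies with $b'=b^\pm$. As $b^\pm$ is deterministic, the resulting vector $X^\pm$ is independent of $Y$. By \eqref{markov}, the two bounds equal $\E\Phi(X^\pm,Y,z)+o(1)$. By Theorem \ref{main-pos} and (J4), the mean over $Y$ is $\PP(\lambda_r(\tau)+b_0>z)$ for the Bessel process with start in $X^\pm$. Propositions \ref{reduction}(1) and \ref{bessel} now give \eqref{goal}.

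\emph{Step 2: the general case.} The vector $b$ is bounded and has variance $\asymp1$. For small $\varepsilon$, let $b''$ consist of its $\lfloor n/2\rfloor$ smallest and $\lceil n/2\rceil$ largest entries. The variance of $b''$ is then bounded below independently of $\varepsilon$. Let $b'$ be the rest of $b$, and let $\nu$ be the empirical measure of $b''$.

For small $\varepsilon$, Proposition \ref{reduction} shows that, with probability tending to $1$, the pair $(X,b'')$ is regular, $z$ has the edge parameter $s+o(1)$ for it, and $X$ is spread. By \eqref{markov} and the symmetry in Theorem \ref{main-pos},
$$\Phi(a,b,z)=\E\,\Phi(b'',X,z)+o(1).$$
Step 1 holds for every sequence of admissible data and thus uniformly. Applying it to $(b'',X)$ completes the proof.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item[\rm(1)] In the freezing regime the weights in \eqref{polar} tend to $1/n$. Then $\Pi(a,z-b)$ becomes $W_1(a,z-b)$, the finite free convolution of the two characteristic polynomials, in accordance with \cite{GM}.
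\item[\rm(2)] As noted in \cite[Section 5]{AHV} on the basis of \cite{RRV}, the variable $\sqrt{\beta/2}\,(A_{\beta,1}-\mathsf a_1)$, with the largest zero $\mathsf a_1$ of the Airy function, tends for $\beta\to\infty$ to a centered normal law with the variance $\sigma_{max}^2$ computed there. By Theorem \ref{main-edge}, this law describes the largest particle of every regular $\beta$-sum if first $N\to\infty$ and then $\beta\to\infty$.
\item[\rm(3)] The chain describes the number of particles above one level $z$ at a time. The full positivity conjecture concerns the joint law of these numbers at several levels, which our argument does not determine.
\end{enumerate}
\end{remarks}

\end{document}
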